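# Stationary relativistic perfect fluids without axial symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Einstein–Euler equations have stationary, asymptotically flat solutions on $\mathbb R\times\mathbb R^3$ whose only Killing fields are the multiples of the time translation. A perfect fluid in equilibrium therefore need not be axisymmetric. The result comes in two variants. The first gives stars of finite radius in vacuum, made of liquid layers that slide along each other and whose densities increase outwards. The second gives smooth solutions for a single polytropic gas with finite mass and unbounded support. In both cases the flow is a relativistic Beltrami field, found by multi-parameter bifurcation from a spherical state. The equation for the interfaces loses a derivative. We solve it with a one-sided energy estimate and an abstract result recalled in an appendix.

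## 1. Introduction

We study a self-gravitating perfect fluid on $\mathbb R\times\mathbb R^3$, with coordinates $(x^0,\mathbf x)$ and a metric $g$ of signature $(-,+,+,+)$. Greek indices run from $0$ to $3$, and $a,b$ from $1$ to $3$. We write $r=|\mathbf x|$, $\mathbf e_r=\mathbf x/r$, $\langle \mathbf x\rangle=(1+r^2)^{1/2}$ and $\sqrt{-g}=\sqrt{-\det g}$. Our solutions are *stationary*: $\partial_0$ is timelike and nothing depends on $x^0$. We call $g$ *asymptotically flat* if the derivatives of order $i\le 2$ of its difference from the Minkowski metric are $O(r^{-1-i})$.

A barotropic fluid is specified by its pressure $p=P(f)$ as a function of the specific enthalpy $f$. The rest-mass density is $P'(f)$ and the energy density is $e=fP'(f)-P(f)$. If $u$ is the four-velocity, put $N^\mu=P'(f)u^\mu$ and $\sigma_\mu=fu_\mu$, so that $f^2=-g^{\mu\nu}\sigma_\mu\sigma_\nu$. The field equations are
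$$R_{\mu\nu}-\tfrac12Rg_{\mu\nu}=8\pi\delta^2T_{\mu\nu},\qquad T_{\mu\nu}=N_\m\sigma_\nu+pg_{\mu\nu}.\tag{1.1}$$
The number $\delta>0$ only measures the size of the body, since $\delta^2g$ solves the usual equations for the same fluid. Differentiating the formula for $f^2$ gives the identity of Lichnerowicz and Carter (see [8]),
$$\nabla_\mu T^\mu{}_\nu=(\nabla_\mu N^\mu)\sigma_\nu+N^\mu(\partial_\mu\sigma_\nu-\partial_\nu\sigma_\mu).\tag{1.2}$$

We call the fluid a *liquid* if $P$ is smooth near $f=1$, with $P(1)=0$ and $P'(1)>0$. Every smooth equation of state $e=e(p)$ with $e(0)>0$ has this form, with $\log f=\int_0^p dp/(e+p)$. This includes constant $e$.

Until Section 6 we take $n+1\geq2$ liquids $P_1,\dots,P_{n+1}$, and write $\rho_j=P_j'(1)$ and $\rho_{n+2}=0$. Given $0<d_1<\dots<d_{n+1}$, the interfaces are
$$\Sigma_j=\{(d_j+\eta_j(\omega))\omega:\omega\in S^2\},$$
where the unknown functions $\eta_j$ are small and have mean zero. They divide $\mathbb R^3$ into a core $\Omega_1$, shells $\Omega_2,\dots,\Omega_{n+1}$ and an exterior $\Omega_{n+2}$. Liquid $j$ fills $\Omega_j$, and the exterior is empty.

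Write $\boldsymbol\sigma=(\sigma_a)$ and $\mathbf N=(N^a)$. In the first $n$ layers we look for *Beltrami flows*,
$$\sigma_0=-E_j,\qquad \nabla\times\boldsymbol\sigma=\frac{\alpha_j}{\rho_j}\sqrt{-g}\,\mathbf N\qquad\text{in }\Omega_j,\quad j\le n.\tag{1.3}$$
Here $E_j>0$ and $\alpha_j\ne0$ are constants, and the curl is the Euclidean one. The last layer is at rest:
$$\sigma_\mu=-E_{n+1}\,g_{0\mu}/g_{00}\qquad\text{in }\Omega_{n+1}.\tag{1.4}$$
In either case both terms on the right of (1.2) vanish. On the interfaces, with Euclidean normal $\mathbf n$, we require
$$\mathbf N\cdot\mathbf n=0\quad\text{on both sides of }\Sigma_j,\tag{1.5}$$
$$p\ \text{ is continuous across }\Sigma_j,\qquad j=1,\dots,n+1.\tag{1.6}$$
Then $n_aT^a{}_\nu$ is continuous. Hence (1.3)–(1.6) imply $\nabla_\mu T^\mu{}_\nu=0$ in the sense of distributions.

### 1.1. Background

Equilibrium often forces symmetry in general relativity. Analytic stationary black holes are static or axisymmetric (Hawking [10]), and static fluid stars are spherical under natural assumptions (Masood-ul-Alam [18]). Lindblom [14] showed that stationary stars are axisymmetric if the fluid is viscous and conducts heat; see also [15].

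Lindblom's argument does not apply to perfect fluids, and in Newtonian gravity the conclusion fails for them. The Dedekind ellipsoids are triaxial figures at rest, supported by internal motion. Chandrasekhar and Elbert [4] computed their first post-Newtonian correction in 1974, and Gürlebeck and Petroff [9] enlarged that family. These works give one term of a formal expansion. To our knowledge it has remained open whether the full equations have any stationary, asymptotically flat perfect fluid solution without axial symmetry.

The rotating stars constructed by Heilig [11] and Makino [17] are axisymmetric. Andersson, Beig and Schmidt [2] constructed static bodies without spatial symmetry, but these are elastic and rely on shear stress. The recent counterexamples to Grad's conjecture [7, 13] give non-axisymmetric steady flows in solid tori, without gravitation.

Our starting point is Seth's work on internal water waves [19], which builds on Lokharu, Seth and Wahlén [16]. We take three ideas from there:

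- each layer carries its own Beltrami field, so Bernoulli's law gives the pressure;
- the problem is reduced to the interfaces;
- a kernel of dimension $n$ is handled by dividing the equations by the amplitudes and solving for $n$ parameters.

In [19] surface tension makes the reduced problem elliptic. A perfect fluid has no surface tension, and we replace it by a sign condition.

### 1.2. Main results and structure of the article

Killing fields are understood to be of class $C^1$.

**Theorem 1.1.** *Take any $n+1\ge2$ liquids with $\rho_1<\dots<\rho_{n+1}$, and any $l\in\mathbb N$. For all small $\delta>0$, equations (1.1) and (1.3)–(1.6) have a stationary, asymptotically flat solution with positive pressure inside the star. The metric is $C^{1,1}$. The interfaces are $C^l$, and so are the metric and the fluid variables up to the boundary of each layer. Every Killing field is a constant multiple of $\partial_0$.*

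**Theorem 1.2.** *There is $\kappa_0>5$ with the following property. Let $\kappa\in(5,\kappa_0)$ and $K>0$, and consider the polytropic gas $p=K\rho^{1+1/\kappa}$, $e=\rho+\kappa p$. The Einstein–Euler equations for this gas have a smooth, stationary, asymptotically flat solution on $\mathbb R\times\mathbb R^3$, with $\rho$ comparable to $\langle\mathbf x\rangle^{-\kappa}$. Every Killing field is a constant multiple of $\partial_0$.*

Each theorem answers the question above, with different restrictions. The stars in Theorem 1.1 contain vortex sheets and have heavier liquid on top, although the density contrast may be arbitrarily small. The gas in Theorem 1.2 is smooth and barotropic but has no surface. We do not obtain an example that is both smooth and of finite radius. We do not continue the Dedekind ellipsoids themselves, and we make no claim of stability.

Section 2 introduces the function spaces. Section 3 reduces the problem to the interfaces, and Section 4 treats the linearisation. Theorem 5.4 is the detailed form of Theorem 1.1. Theorem 1.2 is proved in Section 6.

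### 1.3. Trivial solutions

We perturb the Newtonian star at rest. Let $\Omega_j^0$ be the layers for $\eta=0$, let $\rho=\rho_j$ in $\Omega^0_j$, and let $V_0$ be the decaying solution of $-\Delta V_0=4\pi\rho$. The gravitational acceleration $\gamma(r)=-V_0'(r)$ is positive for $r>0$. There are unique constants $c_j^*$ such that the function
$$p^*=\rho_j(c_j^*+V_0)\quad\text{in }\Omega_j^0$$
is continuous and vanishes at $r=d_{n+1}$. It is strictly decreasing inside the star.

## 2. Functional analytic setting

Let $G\subset SO(3)$ be the tetrahedral group, generated by the cyclic permutation of the coordinates and the sign changes of two coordinates. It acts irreducibly on $\mathbb R^3\cong\mathfrak{so}(3)$. There are no invariant spherical harmonics of degree $1$ or $2$, and those of degree $3$ are the multiples of
$$Y=x_1x_2x_3/r^3.$$
All unknowns are $G$-invariant functions, vector fields or tensors. All our equations respect this restriction.

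Let $Z_1,Z_2,Z_3$ be the components of $\mathbf x\times\nabla$, and let $Z^I$ denote an ordered product of $|I|$ of them. For an integer $s$, let $\mathfrak Y^s$ be the invariant part of $H^s(S^2)^{n+1}$, with inner product
$$\langle\zeta,\zeta'\rangle_s=\sum_{|I|\le s}\int_{S^2}Z^I\zeta\cdot Z^I\zeta'.$$
Harmonics of different degrees are orthogonal. On each degree this product is a multiple of the $L^2$ product.

For $m>3/2$ and $\beta\in\mathbb R$, let $\mathfrak X^m_\beta$ be the space with norm
$$\sum_{j\le n+1}\|k\|_{H^m(\Omega_j^0)}+\sup_{R\ge d_{n+1}}R^\beta\|k(R\,\cdot)\|_{H^m(1<r<2)}.$$
Multiplication maps $\mathfrak X^m_\beta\times\mathfrak X^m_{\beta'}$ to $\mathfrak X^m_{\beta+\beta'}$. Composition with a smooth function is a smooth operation on $\mathfrak X^m_0$.

**Lemma 2.1.** *For $m\ge9/2$ the Laplacian is an isomorphism*

*(i) from $\mathfrak X^m_{3/4}\cap C^1(\mathbb R^3)$ onto $\mathfrak X^{m-2}_{11/4}$;*

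*(ii) from $(\mathbb R\langle\mathbf x\rangle^{-1}\oplus\mathfrak X^m_{3/2})\cap C^1(\mathbb R^3)$ onto $\mathfrak X^{m-2}_{7/2}$.*

*Proof.* Injectivity is Liouville's theorem. A source bounded by $\langle\mathbf x\rangle^{-11/4}$ has Newtonian potential $O(\langle\mathbf x\rangle^{-3/4})$. A source bounded by $\langle\mathbf x\rangle^{-7/2}$ has potential $\text{const}\cdot\langle\mathbf x\rangle^{-1}+O(\langle\mathbf x\rangle^{-3/2})$. Rescaled interior estimates control the derivatives away from the spheres $r=d_j$. Near these spheres, commute the equation with the $Z^I$ and recover the radial derivatives from the equation on each side. This gives the local estimates for integer $m$, and interpolation gives the rest. ∎

Let $\mathbb P_j$ be the $L^2(\Omega_j^0)$-orthogonal projection onto the divergence-free fields tangent to the boundary. Its kernel consists of the gradients. Extending fields by zero, put
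$$\mathcal B=\nabla\times(-\Delta)^{-1},\qquad\mathcal K_j=\mathbb P_j\mathcal B\,\mathbb P_j.$$
Then $\mathcal K_j$ is self-adjoint and $\nabla\times\mathcal K_j\mathbf w=\mathbb P_j\mathbf w$. By the standard Neumann and div–curl estimates, $\mathbb P_j:H^m\to H^m$ and $\mathcal K_j:H^m\to H^{m+1}$ are bounded for $m\ge0$.

## 3. Flattening

We first fix the gauge. With $\Gamma_\nu=g_{\nu\lambda}g^{\mu\mu'}\Gamma^\lambda_{\mu\mu'}$, the Ricci tensor of a stationary metric is
$$R_{\mu\nu}=-\tfrac12g^{ab}\partial_a\partial_bg_{\mu\nu}+Q_{\mu\nu}+\tfrac12(\nabla_\mu\Gamma_\nu+\nabla_\nu\Gamma_\mu).$$
Here $Q$ is quadratic in $\partial g$, with coefficients smooth in $g$. We solve the reduced equations
$$-\tfrac12g^{ab}\partial_a\partial_bg_{\mu\nu}+Q_{\mu\nu}=8\pi\delta^2\left(T_{\mu\nu}-\tfrac12g_{\mu\nu}T^\lambda{}_\lambda\right).\tag{3.1}$$
The usual argument, as in [2, 11], shows that this is enough.

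**Lemma 3.1.** *Let $g\in C^{1,1}$ solve (3.1), with $\nabla_\mu T^\mu{}_\nu=0$ in distributions. Suppose that the derivatives of order $i\le2$ of its difference from the Minkowski metric are bounded by $C_0\delta^2\langle\mathbf x\rangle^{-3/4-i}$. If $\delta$ is small in terms of $C_0$, then (1.1) holds.*

*Proof.* The contracted Bianchi identity holds weakly for $C^{1,1}$ metrics, by mollification. Hence
$$D_{\mu\nu}=\nabla_\mu\Gamma_\nu+\nabla_\nu\Gamma_\mu-g_{\mu\nu}\nabla^\lambda\Gamma_\lambda$$
is weakly divergence-free. Test this with the covector $(-\Gamma_0,\Gamma_1,\Gamma_2,\Gamma_3)$, as the decay allows. With Minkowski coefficients the result is $\sum_\nu\int|\partial\Gamma_\nu|^2$, because $\int\partial_a\Gamma_b\,\partial_b\Gamma_a=\int(\partial_a\Gamma_a)^2$. The remaining terms are bounded by $C\delta^2\int(|\partial\Gamma|+|\Gamma|/r)^2$. Hardy's inequality gives $\Gamma=0$. ∎

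Fix nonzero numbers $\theta_1,\dots,\theta_n$, and let $\tau$ be a small amplitude. We write
$$\begin{gathered}g_{00}=-1+\delta^2k_{00},\qquad g_{0a}=\delta^2\tau k_{0a},\qquad g_{ab}=\mathrm{Id}_{ab}+\delta^2k_{ab},\\ E_j=1+\delta^2c_j,\qquad \boldsymbol\sigma=\delta\tau\theta_j\mathbf v\quad\text{in }\Omega_j,\ j\le n.\end{gathered}\tag{3.2}$$
In the moving layers, $\sqrt{-g}\,\mathbf N=\delta\tau\theta_j\rho_j\mathbf m$, where
$$\mathbf m=\frac{P_j'(f)}{\rho_j}\mathbf y,\qquad y^a=\frac{\sqrt{-g}}f\Big(g^{ab}v_b-\frac{E_jg^{a0}}{\delta\tau\theta_j}\Big).\tag{3.3}$$
These are smooth functions of $(\mathbf v,k,c_j,\delta,\tau)$, since $g^{a0}$ is divisible by $\delta^2\tau$. Equation (1.3), divided by its amplitude, reads $\nabla\times\mathbf v=\alpha_j\mathbf m$.

Since $f-1$ is divisible by $\delta^2$ and $\partial p/\partial\sigma_a=-N^a$, we have
$$p=\delta^2(\hat p_j+\tau^2q_j),\qquad \frac{\partial q_j}{\partial\mathbf v}=-\frac{\rho_j\theta_j^2}{\sqrt{-g}}\,\mathbf m.\tag{3.4}$$
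Here $\hat p_j$ and $q_j$ are smooth, $\hat p_j$ does not depend on $\mathbf v$, and $q_j=0$ when $\mathbf v=0$. In the last layer $p=\delta^2\hat p_{n+1}$. We put $q_{n+1}=q_{n+2}=\hat p_{n+2}=0$.

By time reversal, the $(0,a)$ components of (3.1) are odd in $\tau$ and the others are even. We divide the former by $\delta^2\tau/2$ and the latter by $\delta^2/2$, and call the result the *scaled field equations*. They are smooth in $(\delta,\tau)$ and even in $\tau$, as are $\mathbf m$, $\hat p_j$ and $q_j$. At $\delta=0$ we get
$$-\Delta k=8\pi\rho\,\mathrm{Id},\qquad\mathbf m=\mathbf y=\mathbf v,\qquad\hat p_j=\rho_j(c_j+\tfrac12k_{00}),\qquad q_j=-\tfrac12\rho_j\theta_j^2|\mathbf v|^2.\tag{3.5}$$

*Remark.* In [19] each bifurcation equation vanishes with its own amplitude. Here one layer drives another through $g_{0a}$. This is why the ratios of the amplitudes $\tau\theta_j$ are kept fixed.

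To flatten the interfaces, let $\eta_{j,\ell}$ be the part of $\eta_j$ of degree $\ell$. Take a smooth $\chi$ with small support and $\chi(0)=1$, and set
$$\tilde\eta(r\omega)=\sum_{j,\ell}\chi\big((1+\ell)(r-d_j)\big)\eta_{j,\ell}(\omega),\qquad\Phi(\mathbf x)=\mathbf x+\tilde\eta\,\mathbf e_r,\qquad F=D\Phi.$$
The map $\eta\mapsto\tilde\eta$ is bounded from $\mathfrak Y^s$ to $H^{s+1/2}(\mathbb R^3)$. For $s\geq4$ and small $\eta$, the map $\Phi$ is a diffeomorphism taking $\Omega_j^0$ to $\Omega_j$. It is the identity near the origin and near infinity.

We compose the components of $k$, $\mathbf v$ and $\mathbf m$ with $\Phi$, keeping their names. In the scaled field equations $\nabla$ then becomes $F^{-T}\nabla$. Put
$$\mathbf w=F^T\mathbf v,\qquad\mathbf J=(\det F)F^{-1}\mathbf m.$$
Equations (1.3) and (1.5) become $\nabla\times\mathbf w=\alpha_j\mathbf J$ in $\Omega^0_j$ and $\mathbf J\cdot\mathbf e_r=0$ on its boundary. Both follow from
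$$\mathbf w-\alpha_j\mathcal K_j\mathbf J+(1-\mathbb P_j)(\mathbf J-\mathbf w)=0\qquad\text{in }\Omega_j^0,\quad j\le n.\tag{3.6}$$
Indeed, the two projections of (3.6) are $\mathbf J=\mathbb P_j\mathbf J$ and $\mathbb P_j\mathbf w=\alpha_j\mathcal K_j\mathbf J$.

### 3.1. Reduction to the interfaces

The fields in the next lemma are those of Chandrasekhar and Kendall [5] when $\varrho=1$. The second case is needed in Section 6.

**Lemma 3.2.** *Let either $D=\Omega^0_j$, $j\le n$, and $\varrho=1$, or $D=\mathbb R^3$ and $\varrho=\langle\mathbf x\rangle^{-5}$. There is $\alpha^*>0$ such that the bounded invariant solutions of*
$$\nabla\times\mathbf w=\alpha^*\varrho\,\mathbf w\ \text{ in }D,\qquad\mathbf w\cdot\mathbf e_r=0\ \text{ on }\partial D,$$
*are the multiples of one smooth field $\mathbf w^*\neq0$. It has the following properties.*

- *On each boundary sphere, $\mathbf w^*$ is a nonzero multiple of $\nabla Y$.*
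- *If $0\in D$, we may take $\mathbf w^*=\nabla(x_1x_2x_3)+O(r^3)$.*
- *If $D=\mathbb R^3$, the derivatives of order $i$ of $\mathbf w^*$ are $O(r^{-3-i})$.*

*Proof.* Expand $\mathbf w$ in vector spherical harmonics. The part of degree zero is curl-free and therefore vanishes. For a harmonic $Y_\ell$ of degree $\ell\geq1$, the field
$$S_1(r)Y_\ell\mathbf e_r+S_2(r)\nabla Y_\ell+S(r)\nabla Y_\ell\times\mathbf e_r$$
has curl
$$\ell(\ell+1)r^{-2}SY_\ell\mathbf e_r+S'\nabla Y_\ell+(S_1-S_2')\nabla Y_\ell\times\mathbf e_r.$$
So the equation with constant $\alpha$ is equivalent to
$$S_1=\frac{\ell(\ell+1)S}{\alpha\varrho r^2},\qquad S_2=\frac{S'}{\alpha\varrho},\qquad-\frac{d^2S}{dz^2}+\frac{\ell(\ell+1)}{r^2\varrho^2}S=\alpha^2S,$$
where $z=\int_0^r\varrho$ ranges over a bounded interval. Boundedness and the boundary condition force $S\to0$ at both ends.

In the variable $r$, the origin is a regular singular point with exponents $\ell+1$ and $-\ell$. In the second case, infinity is a regular singular point with $S\sim r^\lambda$, where $\lambda(\lambda+4)=\ell(\ell+1)$. Solutions that vanish at both ends therefore have finite energy. They are the eigenfunctions of the Friedrichs extension of the operator in $z$.

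The form domain of this operator lies in $H_0^1$, so its spectrum is discrete. The lowest eigenvalue is positive, simple and strictly increasing in $\ell$. Let $(\alpha^*)^2$ be its value for $\ell=3$. Only degrees $\ell\ge3$ occur, and degree $3$ occurs once. The solution space is thus one-dimensional.

At a boundary sphere, $S=0$ and $S'\ne0$. Near the origin, $S$ is $r^4$ times a nonvanishing analytic function of $r^2$. At infinity, $S\sim r^{-6}$. The remaining statements follow. ∎

Write $\alpha_j^*$ and $\mathbf w_j^*$ for these objects in $\Omega_j^0$. The layers are simply connected, so the kernel of $1-\alpha^*_j\mathcal K_j$ is spanned by $\mathbf w_j^*$. We impose
$$\int_{\Omega_j^0}(\mathbf w-\mathbf w_j^*)\cdot\mathbf w_j^*=0,\qquad j\le n.\tag{3.7}$$
Finally, we combine the interfaces and the Bernoulli constants into one unknown $\zeta\in\mathfrak Y^s$, with $\zeta_j=\eta_j+c_j-c_j^*$.

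**Proposition 3.3.** *Let $s\ge4$. For $(\zeta,\delta,\tau)$ near zero in $\mathfrak Y^s\times\mathbb R^2$, the scaled field equations together with (3.6) and (3.7) have a unique solution*
$$k\in\mathfrak X^{s+1/2}_{3/4}\cap C^1(\mathbb R^3),\qquad\mathbf w|_{\Omega^0_j}\in H^{s-1/2},\qquad(\alpha_1,\dots,\alpha_n)\in\mathbb R^n$$
*near $(2V_0\mathrm{Id},\mathbf w_j^*,\alpha_j^*)$. It depends smoothly on $(\zeta,\delta,\tau)$ and is even in $\tau$. The solutions for different $s$ agree near zero.*

*Proof.* We have $F\in H^{s-1/2}_{\rm loc}$, and $F=\mathrm{Id}$ outside a fixed compact set. The equations therefore define a smooth map into
$$\mathfrak X^{s-3/2}_{11/4}\times\prod_{j\le n}H^{s-1/2}(\Omega^0_j)\times\mathbb R^n.$$
By (3.5), it vanishes at the stated point when $(\zeta,\delta,\tau)=0$. Its derivative there in $(k,\mathbf w,\alpha)$ is block diagonal. One block is $-\Delta$, which is invertible by Lemma 2.1. The others are
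$$(\dot{\mathbf w},\dot\alpha)\mapsto\Big((1-\alpha_j^*\mathcal K_j)\dot{\mathbf w}-\frac{\dot\alpha}{\alpha_j^*}\mathbf w_j^*,\ \int\dot{\mathbf w}\cdot\mathbf w_j^*\Big).$$
Since $\mathcal K_j$ is smoothing and self-adjoint, the range of $1-\alpha_j^*\mathcal K_j$ is the $L^2$-orthogonal complement of $\mathbf w_j^*$. These blocks are thus invertible too. The implicit function theorem applies, and uniqueness gives the evenness and the agreement for different $s$. ∎

Only (1.6) remains. Let $W_j=(d_j+\eta_j)^2\sqrt{-g}$, evaluated at $r=d_j$. With the solution above inserted, (1.6) is equivalent to
$$\mathcal F[\zeta,\delta,\tau]:=\mathcal F^0+\tau^2\mathcal F^1=0,\tag{3.8}$$
where, on $r=d_j$,
$$\mathcal F^0_j=W_j(\hat p_j-\hat p_{j+1}),\qquad\mathcal F^1_j=W_j(q_j-q_{j+1}).$$
By the trace theorem, $\mathcal F^0$ is smooth with values in $\mathfrak Y^s$, while $\mathcal F^1$ is smooth with values in $\mathfrak Y^{s-1}$ only. Note that $\mathcal F^1_{n+1}=0$.

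## 4. The linearised problem

At $\delta=0$ we have $k=2(V\circ\Phi)\,\mathrm{Id}$, where $V$ is the Newtonian potential of the deformed star. In particular, $\mathcal F^0[\zeta,0,\tau]$ is independent of $\tau$ and vanishes at $\zeta=0$. The operator $A=D_\zeta\mathcal F^0[0,0,0]$ acts on harmonics of degree $\ell$ by a matrix $A(\ell)$. For $\ell=0$,
$$(A(0)\zeta)_j=d_j^2(\rho_j\zeta_j-\rho_{j+1}\zeta_{j+1}).$$
For $\ell\ge1$ the variation of $V$ is a single layer potential, and
$$\begin{gathered}(A(\ell)\zeta)_j=d_j^2(\rho_{j+1}-\rho_j)\big(\gamma(d_j)\zeta_j-\dot V(d_j)\big),\\ \dot V(r)=\frac{4\pi}{2\ell+1}\sum_i(\rho_i-\rho_{i+1})\,d_i^2\,\frac{\min(r,d_i)^\ell}{\max(r,d_i)^{\ell+1}}\,\zeta_i.\end{gathered}\tag{4.1}$$

**Lemma 4.1.** *Assume $\rho_1<\dots<\rho_{n+1}$. Then $A$ is an isomorphism of $\mathfrak Y^s$. There are $c>0$ and an operator $\mathcal T$, acting on each degree by an invertible matrix, such that*
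$$\langle A\zeta,\mathcal T\zeta\rangle_s\ge c\|\zeta\|_s^2.$$
*On all large degrees, $\mathcal T=\operatorname{diag}(1,\dots,1,-1)$.*

*Proof.* The matrix $A(0)$ is triangular and invertible, and degree $1$ does not occur. Let $\ell\ge2$ and $A(\ell)\zeta=0$, so that $\zeta_j=\dot V(d_j)/\gamma(d_j)$. Away from the points $d_j$,
$$(r^2\gamma')'=2\gamma,\qquad(r^2\dot V')'=\ell(\ell+1)\dot V.$$
At $d_j$, the derivative $\gamma'$ jumps by $4\pi(\rho_{j+1}-\rho_j)$, and $\dot V'$ jumps by $\zeta_j$ times this amount. Hence $h=\dot V/\gamma$ is $C^1$ and
$$(r^2\gamma^2h')'=(\ell(\ell+1)-2)\gamma^2h.$$
Since $h\to0$ at zero and at infinity, the maximum principle gives $h=0$. Thus $A(\ell)$ is invertible.

As $\ell\to\infty$, $A(\ell)$ tends to the diagonal matrix with entries $d_j^2(\rho_{j+1}-\rho_j)\gamma(d_j)$. The first $n$ are positive and the last is negative. Take $\mathcal T=\operatorname{diag}(1,\dots,1,-1)$ for large $\ell$, and $\mathcal T=A(\ell)$ on the remaining degrees. ∎

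## 5. Existence result

We first record the regularity needed for the energy estimate.

**Lemma 5.1.** *The solution in Proposition 3.3 is smooth near the origin. If $\zeta$ is a finite sum of spherical harmonics, it is smooth up to the boundary of each layer.*

*Proof.* In the second case $\Phi$ is smooth. Write $\mathbf w=\mathbf z+\nabla\phi$ with $\mathbf z=\alpha_j\mathcal K_j\mathbf J$. Suppose that $\mathbf w\in C^{l,1/2}$ and $k\in C^{l+1,1/2}$ on the closed layers, as is true for $l=1$. The div–curl estimates give $\mathbf z\in C^{l+1,1/2}$.

The equations $\nabla\cdot\mathbf J=0$ and $\mathbf J\cdot\mathbf e_r=0$ form a quasilinear conormal problem for $\phi$. It is uniformly elliptic, since $\partial\mathbf J/\partial\mathbf w$ is close to the identity. Schauder theory gives $\phi\in C^{l+2,1/2}$. Each component of $k$ solves an elliptic transmission problem with a piecewise $C^{l,1/2}$ source, so $k\in C^{l+2,1/2}$. The result follows by induction. The interior version of this argument applies near the origin. ∎

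The next estimate is the main step. It shows that the term which loses a derivative has a sign.

**Proposition 5.2.** *Let $s\ge5$. There is $C$ such that*
$$\langle\mathcal F^1[\zeta,\delta,\tau],\zeta\rangle_s\ge-C$$
*whenever $(\zeta,\delta,\tau)$ is small in $\mathfrak Y^s\times\mathbb R^2$ and $\zeta$ is a finite sum of spherical harmonics.*

*Proof.* The terms with $|I|<s$ are bounded, so fix $I$ with $|I|=s$. Then $Z^I\zeta=Z^I\eta$. We work in one layer $\Omega=\Omega_j^0$, $j\le n$, and write $\mathbf w=\mathbf z+\nabla\phi$ as above. Uniformly in the parameters:

- $\tilde\eta$, $k$ and $\mathbf z$ are bounded in $H^{s+1/2}(\Omega)$, and their traces in $H^s$;
- $F$, $\mathbf v$, $\mathbf w$, $\mathbf J$ and $\nabla\phi$ are bounded in $H^{s-1/2}(\Omega)$, and their traces in $H^{s-1}$.

Write $\equiv$ for equality up to terms that are uniformly bounded in both $L^2(\Omega)$ and $L^2(\partial\Omega)$. We let $Z^I$ act componentwise. Applied to a quantity in the first group it gives a term $\equiv0$. So does a shorter product applied to a quantity in the second group.

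Derivatives of order at most $s/2$ of all these quantities are bounded pointwise. Hence, modulo $\equiv$, the operator $Z^I$ obeys the first-order chain rule on them.

Define
$$\boldsymbol\xi=(Z^I\tilde\eta)F^{-1}\mathbf e_r,\qquad\psi=Z^I\phi-\boldsymbol\xi\cdot\mathbf w.$$
The function $\psi$ is a good unknown in the sense of Alinhac [1]. We have $\boldsymbol\xi\equiv0$. The commutators $[Z_a,\partial_b]$ are constant combinations of first derivatives, so
$$Z^IF\equiv D(F\boldsymbol\xi)\equiv F\,D\boldsymbol\xi,\qquad Z^I\mathbf w\equiv\nabla Z^I\phi.$$
Differentiating $\mathbf w=F^T\mathbf v$ gives $Z^I\mathbf w\equiv F^TZ^I\mathbf v+\nabla(\boldsymbol\xi\cdot\mathbf w)$, that is,
$$F^TZ^I\mathbf v\equiv\nabla\psi.\tag{5.1}$$
Differentiating $\mathbf J=(\det F)F^{-1}\mathbf m$ gives
$$Z^I\mathbf J\equiv M\nabla\psi+(\nabla\cdot\boldsymbol\xi)\mathbf J-(\mathbf J\cdot\nabla)\boldsymbol\xi\equiv M\nabla\psi+\nabla\times(\mathbf J\times\boldsymbol\xi).\tag{5.2}$$
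Here $M=(\det F)F^{-1}(\partial\mathbf m/\partial\mathbf v)F^{-T}$ is close to the identity.

Modulo $\equiv$, the field $Z^I\mathbf J$ equals the corresponding iterated Lie derivative of $\mathbf J$. Rotations preserve divergence-free fields tangent to $\partial\Omega$, so this Lie derivative is orthogonal to $\nabla\psi$. If $\mathbf n$ is the outer normal, then $\mathbf J\cdot\mathbf n=0$ gives
$$\int_\Omega\nabla\times(\mathbf J\times\boldsymbol\xi)\cdot\nabla\psi=\int_{\partial\Omega}(\mathbf n\cdot\boldsymbol\xi)\,\mathbf J\cdot\nabla\psi.$$
Pairing (5.2) with $\nabla\psi$ therefore yields
$$\int_{\partial\Omega}(\mathbf n\cdot\boldsymbol\xi)\,\mathbf J\cdot\nabla\psi\le-\tfrac12\|\nabla\psi\|_{L^2(\Omega)}^2+C\|\nabla\psi\|_{L^2(\Omega)}\le C'.\tag{5.3}$$

It remains to identify the left side. By (5.1), $\mathbf J\cdot\nabla\psi\equiv(\det F)\,\mathbf m\cdot Z^I\mathbf v$. Moreover,
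$$F\mathbf e_r=(1+\partial_r\tilde\eta)\mathbf e_r,\qquad\det F=(1+\partial_r\tilde\eta)(1+\tilde\eta/r)^2.$$
On a boundary sphere $r=d_i$ we thus have
$$d_i^2(\det F)\,\mathbf e_r\cdot\boldsymbol\xi=(d_i+\eta_i)^2Z^I\eta_i,$$
while (3.4) gives
$$Z^I(W_iq_j)\equiv-\rho_j\theta_j^2(d_i+\eta_i)^2\,\mathbf m\cdot Z^I\mathbf v.$$
Multiplying (5.3) by $-\rho_j\theta_j^2$, we obtain
$$\int_{S^2}Z^I\eta_j\,Z^I(W_jq_j)-\int_{S^2}Z^I\eta_{j-1}\,Z^I(W_{j-1}q_j)\ge-C.$$
The second integral is absent for $j=1$. Summing over $j\le n$ and over $I$ proves the proposition. ∎

Symmetries are excluded by an argument at the centre of the body.

**Lemma 5.3.** *Consider a $G$-invariant stationary solution of (1.1) that is smooth near the line $\mathbf x=0$. Suppose that there $P'(f)>0$ and $\sigma_0$ is a nonzero constant. Assume that $p$ has a nondegenerate maximum at $\mathbf x=0$, and that $\nabla\times\boldsymbol\sigma$ does not vanish identically in any neighbourhood of $0$. Then every Killing field is a constant multiple of $\partial_0$ near the origin $o$ of spacetime.*

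*Proof.* A Killing field preserves $T$. Since $e+p>0$, it preserves $p$ and $u$, and hence $\sigma$. It is therefore tangent to the critical set of $p$, which near $o$ is the line $\mathbf x=0$. After subtracting a multiple of $\partial_0$, we may assume that it vanishes at $o$.

Let $\mathfrak h$ be the space of germs of Killing fields vanishing at $o$. Taking the derivative at $o$ embeds $\mathfrak h$ in the infinitesimal Lorentz transformations that fix $u(o)$, that is, in $\mathfrak{so}(3)$. The image is $G$-invariant, so it is either zero or all of $\mathfrak{so}(3)$.

In the second case, these fields are the linear rotations in normal coordinates $(t,\mathbf X)$ at $o$. The invariant form $\sigma$ is then a combination of $dt$ and $d|\mathbf X|$, with coefficients depending only on $t$ and $|\mathbf X|$. Thus $\sigma\wedge d\sigma=0$ near $o$. But $d\sigma$ contains no $dx^0$, so the part of $\sigma\wedge d\sigma$ containing $dx^0$ is $\sigma_0\,dx^0\wedge d\sigma$. Hence $d\sigma=0$ near $o$, a contradiction. ∎

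**Theorem 5.4.** *Let $s\ge5$ and $\rho_1<\dots<\rho_{n+1}$, and fix the radii $d_j$ and nonzero numbers $\theta_j$. There is $\epsilon>0$ such that (3.8) has a solution $\zeta\in\mathfrak Y^s$ whenever $0<\delta<\epsilon$ and $0<|\tau|<\epsilon$. It defines a stationary, asymptotically flat solution of (1.1) and (1.3)–(1.6), with positive pressure inside the star. Every Killing field is a constant multiple of $\partial_0$. As $(\delta,\tau)\to0$,*
$$\alpha_j\to\alpha_j^*,\qquad\mathbf w\to\mathbf w_j^*\ \text{ in }H^{s-1/2}(\Omega_j^0),\qquad\eta=\tau^2\eta^*+o(\tau^2)\ \text{ in }\mathfrak Y^{s-1},$$
*where $\eta^*$ is the mean-zero part of $-A^{-1}\mathcal F^1[0,0,0]$.*

*Proof.* Put $R=(\delta+|\tau|)^{1/2}$, and let $\zeta$ be a finite sum of harmonics with $\|\zeta\|_s=R$. Smoothness of $\mathcal F^0$ gives $\|\mathcal F^0-A\zeta\|_s\le CR^2$.

The first $n$ components of $\mathcal T\zeta-\zeta$ have uniformly bounded degree, and $\mathcal F^1_{n+1}=0$. So Proposition 5.2 gives $\langle\mathcal F^1,\mathcal T\zeta\rangle_s\ge-C$. By Lemma 4.1,
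$$\langle\mathcal F[\zeta,\delta,\tau],\mathcal T\zeta\rangle_s\ge cR^2-CR^3-C\tau^2>0$$
when $\epsilon$ is small.

Apply Theorem A.1 with $X=\mathfrak Y^s$, $X'=\mathfrak Y^{s-1}$, the spaces $X_L$ of harmonics of degree at most $L$, and
$$\mathfrak a(\zeta,\zeta')=\langle\mathcal F[\zeta,\delta,\tau],\mathcal T\zeta'\rangle_s.$$
Here all derivatives are moved onto the smooth factor. Continuity in $X'$ follows from Proposition 3.3 with $s-1$. Since $\mathcal T$ maps each $X_L$ onto itself, we obtain a solution of (3.8) with $\|\zeta\|_s\le R$. The limits of $\alpha_j$ and $\mathbf w$ follow.

Equations (1.3)–(1.6) now hold, so $T$ is divergence-free and Lemma 3.1 gives (1.1). The scaled field equations show that $\Delta k\in\mathfrak X^{s-3/2}_{7/2}$. Lemma 2.1(ii) then gives asymptotic flatness.

On each closed layer, $(p\circ\Phi)/\delta^2$ is $C^2$-close to $p^*$. It vanishes on the outer surface and is radially decreasing in the last layer, so it is positive inside the star. By $G$-invariance, $\nabla p(0)=0$, and this critical point is a nondegenerate maximum.

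Near the origin, $\nabla\times\mathbf w=\alpha_1\mathbf J$ is $C^2$-close to $\alpha_1^*\mathbf w_1^*$, whose second-order jet is nonzero. Thus Lemma 5.3 applies. Along a curve transverse to the interfaces, the first-order jet of a Killing field solves a linear ordinary differential equation with bounded coefficients. So the conclusion of that lemma extends to all of spacetime.

It remains to expand $\eta$. If $\tau=0$ and $\zeta$ is constant, the equations for $k_{00}$ and $k_{ab}$ decouple from the rest and are invariant under all rotations. The implicit function theorem in the rotation-invariant subspace, together with uniqueness, shows that their solution is invariant. So $\mathcal F^0$ is constant on $S^2$. As $A(0)$ is invertible, there is a constant $\zeta^0(\delta)=O(\delta)$ with $\mathcal F^0[\zeta^0(\delta),\delta,0]=0$.

The map $\mathcal F^0$ is even in $\tau$, and independent of $\tau$ at $\delta=0$. Therefore $\mathcal F^0[\zeta^0,\delta,\tau]=O(\delta\tau^2)$. In $\mathfrak Y^{s-1}$, equation (3.8) becomes
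$$(A+o(1))(\zeta-\zeta^0)=-\tau^2\mathcal F^1[0,0,0]+o(\tau^2),$$
which gives the expansion. ∎

Theorem 1.1 follows by taking $s$ large.

*Remark.* For $n=1$ the deformation reaches the outer surface. By Lemma 3.2, $\mathcal F_1^1[0,0,0]$ is a nonzero multiple of the nonconstant function $|\nabla Y|^2$ on $S^2$, so $\eta^*\ne0$. By (4.1), the lower left entry of $A(\ell)$ is nonzero for $\ell\geq1$. Since $\mathcal F_2^1=0$, the equality $\eta_2^*=0$ would force $\eta_1^*=0$.

## 6. A smooth gas

We now prove Theorem 1.2. There are no interfaces, and we define $\mathfrak X^m_\beta$ using $H^m(r<2)$ and the supremum over $R\ge1$. Lemma 2.1 remains true. The kernel is now two-dimensional. It consists of a Beltrami field and the dilation of the Newtonian star, and our two parameters are $\alpha$ and $\kappa$.

### 6.1. The scaled problem

Take
$$P(f)=\frac3{4\pi}\,\frac{\delta^2H^{\kappa+1}}{\kappa+1},\qquad H=\frac{f-1}{\delta^2}.$$
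This is a polytrope of index $\kappa$, with $\rho=P'(f)=\frac3{4\pi}H^\kappa$. Multiplying the metric by a constant divides $P$ by that constant, so every $K>0$ can be reached afterwards.

Use (3.2) and the definition of $\mathbf y$ in (3.3), with $E=\theta=1$. At $\delta=0$,
$$H=\tfrac12k_{00}-\tfrac12\tau^2|\mathbf v|^2,\qquad\mathbf y=\mathbf v,\qquad-\Delta k=6H^\kappa\,\mathrm{Id}.$$
In this section $V_0=\langle\mathbf x\rangle^{-1}$, so that $-\Delta V_0=3V_0^5$. Let $\alpha^*$ and $\mathbf w^*$ come from the second case of Lemma 3.2. We solve the scaled field equations together with $k_{00}(0)=2$ and
$$\begin{gathered}\mathbf v=\nabla\phi+\alpha\mathcal B(H^\kappa\mathbf y),\qquad\nabla\cdot\mathbf y+\kappa\,\mathbf y\cdot\nabla\log H=\lambda V_0^5,\\ \int V_0^5(\mathbf v-\mathbf w^*)\cdot\mathbf w^*=0.\end{gathered}\tag{6.1}$$
The unknowns are $\kappa,\alpha,\lambda\in\mathbb R$ and, componentwise,
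$$k\in\mathbb RV_0\oplus\mathfrak X^6_{3/2},\qquad\mathbf v\in\mathfrak X^5_{3/4},\qquad\phi\in\mathfrak X^6_{-1/4}/\mathbb R.$$
For $\delta=\tau=0$ a solution is given by $k=2V_0\mathrm{Id}$, $\kappa=5$, $\mathbf v=\mathbf w^*$, $\alpha=\alpha^*$ and $\lambda=0$. Here $\phi$ is a potential of the curl-free field $\mathbf w^*-\alpha^*\mathcal B(V_0^5\mathbf w^*)$.

Near this solution the system is smooth. Every term of $H$ contains a factor $k$ or two factors $\mathbf v$, so $H/V_0$ is close to $1$ in $\mathfrak X_0^5$. It follows that
$$H^\kappa\in\mathfrak X^5_4,\qquad\nabla\log H\in\mathfrak X_1^4,\qquad\mathbf y\in\mathfrak X^5_{3/4}$$
depend smoothly on all variables. The field equations take values in $\mathfrak X^4_{7/2}$. The first two equations of (6.1) take values in $\mathfrak X_{3/4}^5$ and $\mathfrak X^4_{7/4}$.

Multiplying the second equation of (6.1) by $H^\kappa$ and integrating gives $\lambda=0$. Hence $H^\kappa\mathbf y$ is divergence-free and
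$$\nabla\times\mathbf v=\alpha H^\kappa\mathbf y.\tag{6.2}$$
This is a Beltrami flow in the sense of (1.3).

**Lemma 6.1.** *Let $L\phi=V_0^{-5}\nabla\cdot(V_0^5\nabla\phi)$. Then $(\phi,\lambda)\mapsto L\phi-\lambda V_0^5$ is an isomorphism from $(\mathfrak X^6_{-1/4}/\mathbb R)\times\mathbb R$ onto $\mathfrak X^4_{7/4}$.*

*Proof.* At infinity, $L\langle\mathbf x\rangle^\beta=(\beta(\beta-4)+o(1))\langle\mathbf x\rangle^{\beta-2}$. So there is a radial $\chi\in C_c^\infty$, $\chi\geq0$, such that
$$(L-\chi)\langle\mathbf x\rangle^\beta\le-\tfrac12\langle\mathbf x\rangle^{\beta-2}\qquad\text{for }\beta=\tfrac14\text{ and }\beta=1.$$
Given a source in $\mathfrak X^4_{7/4}$, solve the Dirichlet problem for $L-\chi$ on growing balls. The first barrier and rescaled interior estimates give a limit in $\mathfrak X^6_{-1/4}$. Comparison with small multiples of the second barrier gives uniqueness.

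Thus $L-\chi$ is an isomorphism, and $L$ is Fredholm of index zero. If $L\phi=0$, integration by parts gives $\int V_0^5|\nabla\phi|^2=0$, so the kernel consists of the constants. The range therefore has codimension one. It is annihilated by integration against $V_0^5$, so it does not contain $V_0^5$. ∎

**Proposition 6.2.** *For small $(\delta,\tau)$ the system has a locally unique solution, which depends smoothly on $(\delta,\tau)$.*

*Proof.* At $\delta=\tau=0$ the field equations involve only $(k,\kappa)$. The derivative is therefore block triangular, and it suffices to invert the diagonal blocks.

The block in $(k,\kappa)$ includes the condition $k_{00}(0)=2$. It is Fredholm of index zero by Lemma 2.1(ii). For an element of its kernel, $\dot V=\dot k_{00}/2$ satisfies
$$-\Delta\dot V-15V_0^4\dot V=3\dot\kappa\,V_0^5\log V_0,\qquad\dot V(0)=0.$$
We use the known fact [3] that the decaying finite-energy solutions of $\Delta h+15V_0^4h=0$ are spanned by the $\partial_aV_0$ and $V_1=\frac12V_0+\mathbf x\cdot\nabla V_0$. Only the multiples of $V_1$ are $G$-invariant.

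Differentiating $\int V^6$ and $\int V^6\log V$ along $V=t^{1/2}V_0(t\mathbf x)$ at $t=1$ gives
$$\int V_0^5V_1=0,\qquad\int V_0^5V_1\log V_0=\frac1{12}\int V_0^6\ne0.$$
Pairing the equation with $V_1$ now gives $\dot\kappa=0$. Since $V_1(0)\ne0$, we get $\dot V=0$. The other components of $\dot k$ are harmonic and decay, so they vanish.

Consider next the block in $(\mathbf v,\phi,\lambda,\alpha)$. The operator $\mathcal B:\mathfrak X_4^5\to\mathfrak X_2^6$ is bounded, and hence compact into $\mathfrak X^5_{3/4}$. By Lemma 6.1 this block is Fredholm of index zero. For an element of its kernel, integration gives $\dot\lambda=0$, and then
$$\nabla\times\dot{\mathbf v}-\alpha^*V_0^5\dot{\mathbf v}=\dot\alpha V_0^5\mathbf w^*.$$
Pair this with $\mathbf w^*$. There is no boundary term because $\mathbf w^*=O(r^{-3})$, so $\dot\alpha=0$. Lemma 3.2 and the last equation of (6.1) give $\dot{\mathbf v}=0$, and then $\nabla\dot\phi=0$. Both blocks are invertible, and the implicit function theorem applies. ∎

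### 6.2. Proof of Theorem 1.2

Let $\delta>0$ and $\tau\neq0$ be small. The solution of Proposition 6.2 is smooth, by the interior argument of Lemma 5.1. By (6.2), (1.2) and Lemma 3.1, it solves (1.1). It is asymptotically flat, and $H$ is comparable to $V_0$.

Near the origin, $H$ is $C^2$-close to $V_0$, and $\nabla\times\mathbf v$ is $C^2$-close to $\alpha^*V_0^5\mathbf w^*$. As in Theorem 5.4, Lemma 5.3 shows that every Killing field is a constant multiple of $\partial_0$.

It remains to find the values taken by $\kappa(\delta,\tau)$. At $\delta=0$ put $V=k_{00}/2$, $\mathbf U=\tau\mathbf v$ and $\hat p=\rho H/(\kappa+1)$. Then $H=V-\frac12|\mathbf U|^2$, and (6.2) gives
$$\nabla\cdot(\rho\,\mathbf U\otimes\mathbf U)+\nabla\hat p=\rho\nabla V,\qquad-\Delta V=4\pi\rho.$$
Multiply the first equation by $\mathbf x$ and integrate, using $\int\rho\,\mathbf x\cdot\nabla V=-\frac12\int\rho V$. Separately, integrate the formula for $H$ against $\rho$. We obtain
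$$2\int\rho|\mathbf U|^2+6\int\hat p=\int\rho V=(\kappa+1)\int\hat p+\frac12\int\rho|\mathbf U|^2.$$
Hence $\kappa(0,\tau)>5=\kappa(0,0)$ for $\tau\ne0$.

Fix a small $\tau_0>0$ and put $\kappa_0=\kappa(0,\tau_0)$. Any number in $(5,\kappa_0)$ lies strictly between $\kappa(\delta,0)$ and $\kappa(\delta,\tau_0)$ once $\delta>0$ is small enough. It therefore equals $\kappa(\delta,\tau)$ for some $\tau\in(0,\tau_0)$. ∎

## Appendix A. An existence theorem with loss of derivatives

The following is a form of Kato's theorem on locally coercive equations [12]. We include the short proof.

**Theorem A.1.** *Let $X$ be a Hilbert space, compactly embedded in a Banach space $X'$. Let $X_1\subset X_2\subset\cdots$ be finite-dimensional subspaces of $X$, with union $X_\infty$, and let $B$ be the closed ball of radius $R$ in $X$. Suppose that $\mathfrak a:B\times X_\infty\to\mathbb R$ satisfies:*

*(i) $\mathfrak a(\zeta,\cdot)$ is linear for every $\zeta$;*

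*(ii) $\mathfrak a(\cdot,\zeta')$ is continuous in the norm of $X'$ for every $\zeta'$;*

*(iii) $\mathfrak a(\zeta,\zeta)>0$ whenever $\zeta\in X_\infty$ and $\|\zeta\|_X=R$.*

*Then there is $\zeta\in B$ such that $\mathfrak a(\zeta,\zeta')=0$ for all $\zeta'\in X_\infty$.*

*Proof.* On $B\cap X_L$, the functionals $\mathfrak a(\zeta,\cdot)|_{X_L}$ define a continuous vector field that points outwards on the boundary. By Brouwer's theorem it has a zero $\zeta_L$; see [6, §9.1]. A subsequence converges to some $\zeta\in B$, weakly in $X$ and strongly in $X'$. For fixed $\zeta'$ we have $\mathfrak a(\zeta_L,\zeta')=0$ for all large $L$, and (ii) allows us to pass to the limit. ∎
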